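\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\nZ}{\mathbb{Z}}
\newcommand{\nN}{\mathbb{N}}
\newcommand{\nC}{\mathbb{C}}
\newcommand{\nO}{\mathbb{O}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\La}{\Lambda}
\newcommand{\pC}{{}^{p}C}
\newcommand{\fW}{{}^{f}W}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
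\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\ch}{ch}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Exa}[Th]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Th]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cellular structure of the $p$-canonical basis]{Cellular structure of the $p$-canonical basis of affine Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for large $p$, the $p$-canonical basis of any affine Hecke algebra is compatible with the filtration by two-sided cells, and that on each layer it is given by tilting modules for the reductive centraliser of a unipotent element. We deduce a classification of the left, right and two-sided $p$-cells.
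\end{abstract}

\maketitle

\section{Introduction}

The two-sided Kazhdan-Lusztig cells filter an affine Hecke algebra by finitely many ideals, and the layers are close to being matrix algebras over commutative rings. Koenig and Xi \cite{KX} took this as the model for their affine cellular algebras, and verified their axioms in extended affine type $A$. Guilhot and Miemietz \cite{GM} did the same in rank two with generic parameters, and Guilhot \cite{G} treated the lowest cell in all types.

For equal parameters the layers are understood in general. Let $G$ be a connected complex reductive group with Weyl group $W_f$ and character lattice $X$, and let $\cH$ be the Hecke algebra of $W=W_f\ltimes X$. Lusztig \cite{L1} attached to each two-sided cell $\bc$ a unipotent class in $G$. Let $F_\bc$ be the reductive centraliser of an element of this class. Bezrukavnikov and Ostrik \cite{BO} found a product of matrix algebras $\La_\bc=\prod_{y\in Y_\bc}\La_y$ with an action of $F_\bc$, whose simple equivariant bimodules $L_w$ correspond to the Kazhdan-Lusztig basis elements $C_w$, $w\in\bc$.

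In characteristic $p$ the basis that controls representation theory is the $p$-canonical basis $\{\pC_w\}$, see \cite{JW,AMRW}. It has its own cells, the $p$-cells of Jensen \cite{Je}. In an affine Weyl group it differs from the Kazhdan-Lusztig basis for every $p$, and there are infinitely many $p$-cells. Its relation to the cell filtration has been studied in special cases. On the spherical part of the lowest cell it is given by tilting modules for $G$ \cite{JMW2}. In the antispherical module, following Andersen \cite{A2}, Achar, Hardesty and Riche showed that cells are unions of $p$-cells for large $p$, and conjectured a description of these $p$-cells by tilting modules for $F_\bc$ \cite{AHR1,AHR2}. Achar and Hardesty \cite{AH} related these tilting modules, for $p$ above the Coxeter number, to the elements of $W$ which are minimal in their double $W_f$-cosets. The subregular and submaximal $p$-cells are studied in \cite{MRT}.

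We determine the $p$-canonical basis on the whole of every layer, in all types. A \emph{tilting bimodule} is an equivariant $\La_\bc$-bimodule over the Witt vectors of $\overline{\mathbb F}_p$ which is a tilting module for $F_\bc^\circ$ (see Section \ref{tilt}).

\begin{Th}\label{basis}
There is a bound, depending only on $G$, such that the following hold for all primes $p$ above it and all two-sided cells $\bc$ of $W$.
\begin{enumerate}
\item The elements $\pC_w$ with $w\leq_{LR}\bc$ form a basis of the Kazhdan-Lusztig ideal $\cH_{\leq\bc}$.
\item There is a bijection $w\mapsto T_w$ from $\bc$ to the set of isomorphism classes of indecomposable tilting bimodules such that
$$\pC_w\equiv\sum_{x\in\bc}\,[T_w\otimes\nC:L_x]\;C_x \mod \cH_{<\bc}.$$
\end{enumerate}
\end{Th}

For a connected reductive group $H$, let $\fC(H)$ be the poset of cells of its tilting modules in characteristic $p$ with respect to the tensor product.

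\begin{Th}\label{cells}
The following hold for all sufficiently large $p$.
\begin{enumerate}
\item Each two-sided cell $\bc$ is a union of two-sided $p$-cells, and these form a poset isomorphic to $\fC(F_\bc^\circ)/F_\bc$. The left $p$-cells in $\bc$ form a poset isomorphic to $(Y_\bc\times\fC(F_\bc^\circ))/F_\bc$, where $Y_\bc$ has the trivial order. So do the right $p$-cells.
\item The left $p$-cells in a two-sided $p$-cell are finite in number and pairwise incomparable. Each two-sided $p$-cell contains exactly one antispherical right $p$-cell.
\item The two-sided $p$-cells of $W$ are in bijection with the $G$-conjugacy classes of sequences $(\varphi_0,\varphi_1,\dots)$ of homomorphisms $SL_2(\nC)\ra G$ such that the images commute with each other, almost all $\varphi_i$ are trivial, and the identity component of the common centraliser is a torus.
\end{enumerate}
\end{Th}

Part (3) is the modular counterpart of Lusztig's bijection with unipotent classes, which is recovered by keeping only $\varphi_0$. The antispherical part of (1) is the classification of $p$-cells conjectured in \cite[\S 5.3]{AHR2}, for large $p$.

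The bound on $p$ does not depend on $w$. We do not compute it, and Remark \ref{large} explains why it cannot be small in Theorem \ref{basis}. We do not determine the terms of $\pC_w$ in lower cells.

The proof rests on a rigidity property of tilting modules (Theorem \ref{rigid}): an integral form of the tensor category of representations of a reductive group which contains a certain finite set of morphisms has to be the tilting form. This reduces the comparison of parity complexes with tilting modules to finitely many conditions. As in \cite{AJS}, these hold for almost all $p$.

\section{Tilting modules and integral forms}\label{tilt}

In this section $F$ is a complex reductive group, $H=F^\circ$ and $\Pi=F/H$. We fix a finite-dimensional algebra $\La=\prod_{y\in Y}\La_y$, where each $\La_y$ is a matrix algebra with unit $e_y$, together with a rational action of $F$ on $\La$. Then $\Pi$ acts on $Y$.

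\subsection{Large coefficient rings}
A \emph{coefficient ring} is a subring $\nO\subset\nC$ isomorphic to the ring of Witt vectors of $k=\overline{\mathbb F}_p$, for some prime $p$. A statement holds \emph{for large $\nO$} if it holds for all coefficient rings containing some fixed finite subset of $\nC$. Such a statement covers almost all primes, by the following variant of Cassels' embedding theorem \cite{Ca}.

\begin{Lem}\label{embed}
Every finite subset of $\nC$ lies in a coefficient ring of residue characteristic $p$, for all but finitely many $p$.
\end{Lem}

\begin{proof}
The subset lies in a finitely generated ring $R\subset\nC$ which is \'etale over a polynomial subring $\nZ[x_1,\dots,x_r]$. For almost all $p$ there is a homomorphism $R\ra k$. Lift the images of the $x_i$ to algebraically independent Witt vectors. By \'etaleness we obtain a homomorphism from $R$ to the Witt ring. It is injective, since every non-zero ideal of $R$ contains a non-zero element of $\nZ[x_1,\dots,x_r]$. The Witt ring has the cardinality of the continuum, so it embeds in $\nC$ over $R$.
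\end{proof}

Over some finitely generated subring of $\nC$, the group $F$ has a smooth affine model whose identity component comes from the split form of $H$ over $\nZ$, and each of whose components has a point. We fix such a model, and likewise a model of $\La$. For large $\nO$ we obtain a group and an algebra over $\nO$, which we again denote by $F$ and $\La$. Any finite collection of representations and morphisms is defined over $\nO$ for large $\nO$, and any two models become isomorphic. We always assume that $2|\Pi|$ is invertible in $\nO$.

\subsection{Tilting modules and bimodules}
Modules over $\nO$ are free of finite rank. Let $X^+$ be the monoid of dominant weights of $H$, and let $\Delta(\lambda)$ and $\nabla(\lambda)$ be the Weyl and dual Weyl modules. An $F$-module is \emph{tilting} if its restriction to $H$ has both a Weyl filtration and a good filtration. We use the following facts, see \cite[II.4, II.B, II.E]{Ja}.

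Tilting modules are closed under direct summands, tensor products, and the induction functor $\Ind$ from $H$ to $F$. Morphisms between tilting $H$-modules commute with reduction modulo $p$, and the indecomposable tilting module $T(\lambda)$ over $\nO$ reduces to the one over $k$. A given complex representation is tilting for large $\nO$, because over $\nC$ it is a sum of Weyl modules and also a sum of dual Weyl modules. If $M$ is an $F$-module and $D$ is an $H$-module, then $\Ind(M\otimes D)=M\otimes\Ind D$. In particular $M$ is a summand of $\Ind M=\nO[\Pi]\otimes M$.

\begin{Def}
A \emph{tilting bimodule} is an $F$-equivariant $\La$-bimodule over $\nO$ which is tilting as an $F$-module.
\end{Def}

Over $\nC$, and hence for large $\nO$, the multiplication $\La\otimes\La\ra\La$ splits as a map of equivariant bimodules, and each unit map $\nO\ra\La_y$ splits as a map of $H$-modules. So every equivariant left $\La$-module $M$ is naturally a summand of $\La\otimes M$, and similarly on the right. Also $M\otimes_\La M'$ is a summand of $M\otimes M'$. In particular tilting bimodules are closed under $\otimes_\La$. They satisfy the Krull-Schmidt theorem, since $\nO$ is complete.

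\subsection{Rigidity}\label{rigidity}
Let $\omega_1,\dots,\omega_r$ generate the monoid $X^+$. Fix a self-dual representation $V$ of $F$ which contains $\nC[\Pi]$, $\La$ and two copies of the trivial representation, and whose restriction to $H$ contains all the $\nabla(\omega_i)$. We write $V^n$ for $V^{\otimes n}$. For large $\nO$ these subrepresentations are summands of $V$ over $\nO$, and $V$ is tilting. Each $T(\lambda)$ is then a summand of some $V^n$. By induction to $F$, every tilting $F$-module is a summand of $V^n$ for all large $n$.

A \emph{lattice} in a complex vector space is the $\nO$-span of a basis.

\begin{Def}
An \emph{integral form} is a family of lattices $\cL(m,n)\subset\Hom_F(V_\nC^m,V_\nC^n)$, $m,n\geq0$, which contains the identity maps and is closed under composition and tensor product. The \emph{tilting form} $\cT$ consists of the morphisms defined over $\nO$.
\end{Def}

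\begin{Th}\label{rigid}
There is a finite set $\Sigma$ of $F$-morphisms between tensor powers of $V_\nC$ such that, for large $\nO$, the tilting form is the only integral form containing $\Sigma$.
\end{Th}

We first prove finite generation for the connected group. The induction below follows the pattern of Elias' light ladders \cite{E}; see also \cite{A3}.

\begin{Lem}\label{fg}
There is a finite set $\Sigma_H$ of $H$-morphisms between tensor powers of $V_\nC$ with the following property. For large $\nO$, the $H$-morphisms $V^m\ra V^n$ over $\nO$ are the $\nO$-linear combinations of composites of maps $1\otimes g\otimes 1$ with $g\in\Sigma_H$.
\end{Lem}

\begin{proof}
Let $U\subset H$ be the positive unipotent subgroup. Over $\nZ$, the sum $\bigoplus_\lambda\nabla(\lambda)$ is a ring of functions on $H$, and the highest weight spaces have generators $z_\lambda$ with $z_\lambda z_\mu=z_{\lambda+\mu}$. By Frobenius reciprocity, a morphism to $\nabla(\lambda)$ is determined by its restriction to the $\lambda$-weight space. For a sequence $\bi=(i_1,\dots,i_n)$ of weight $\lambda=\sum_l\omega_{i_l}$, put
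$$V(\bi)=\nabla(\omega_{i_1})\otimes\dots\otimes\nabla(\omega_{i_n}),\qquad z_\bi=z_{\omega_{i_1}}\otimes\dots\otimes z_{\omega_{i_n}},$$
and let $\pi_\bi:V(\bi)\ra\nabla(\lambda)$ be the multiplication map. We regard $V(\bi)$ as a summand of $V^n$.

Choose a $\nZ$-form $V_\nZ$ of the $H$-module $V$, and let
$$N=\bigoplus_{\lambda\in X^+}(\nabla(\lambda)\otimes V_\nZ)^U.$$
Multiplication by the $z_\nu$ makes $N$ a module over the Noetherian ring $\nZ[X^+]$. In characteristic zero, a $U$-invariant vector of $\nabla(\lambda)\otimes V$ is determined by its component in $z_\lambda\otimes V$. So $N$ embeds in $\nZ[X^+]\otimes V_\nZ$, and is finitely generated. Choose generators $b_1,\dots,b_q$, where $b_l\in\nabla(\lambda_l)\otimes V_\nZ$ has weight $\mu_l$. By flatness they also generate the analogous module over $\nO$.

Let $\Sigma_H$ consist of the following maps, which exist over $\nC$ by complete reducibility:
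\begin{enumerate}
\item[(a)] the duality maps $V^2\ra V^0$ and $V^0\ra V^2$, and the projections of $V$ onto the $\nabla(\omega_i)$;
\item[(b)] for each relation $\bi=\bj$ in a finite presentation of the monoid $X^+$, maps in both directions between $V(\bi)$ and $V(\bj)$ which exchange $z_\bi$ and $z_\bj$;
\item[(c)] for each $l$, a map $h_l:V(\bj_l)\ra V(\bi_l)\otimes V$ with $(\pi_{\bi_l}\otimes1)h_l(z_{\bj_l})=b_l$, where $\bi_l$ and $\bj_l$ are sequences of weights $\lambda_l$ and $\mu_l$.
\end{enumerate}
In (b) we use that finitely generated commutative monoids are finitely presented. Take $\nO$ so large that all these maps are defined over it, and let $\cC$ be the class of morphisms which they generate as in the statement.

By (b), for any two sequences $\bi,\bj$ of the same weight there is $g\in\cC$ with $g(z_\bi)=z_\bj$, and then $\pi_\bj g=\pi_\bi$. Tensoring the $h_l$ on the left with identity maps and taking linear combinations, we obtain:
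\begin{enumerate}
\item[($\dagger$)] if $\bi,\bj$ have weights $\lambda,\mu$ and $b\in(\nabla(\lambda)\otimes V)^U$ has weight $\mu$, then there is a map $h:V(\bj)\ra V(\bi)\otimes V$ in $\cC$ with $(\pi_\bi\otimes1)h(z_\bj)=b$.
\end{enumerate}

\emph{Claim.} If $\bi$ has weight $\lambda$, then every morphism $V^n\ra\nabla(\lambda)$ has the form $\pi_\bi f$ with $f\in\cC$.

For the empty sequence this says that $\cC$ contains all morphisms $V^n\ra V^0$, and the lemma follows by duality.

\emph{Proof of Claim.} We use induction on $n$, the case $n=0$ being clear. Put $D=\nabla(\lambda)\otimes V$. By duality, to pass from $n$ to $n+1$ we must write every $g:V^n\ra D$ as $(\pi_\bi\otimes1)f$ with $f\in\cC$. Choose a good filtration $0=D_0\subset D_1\subset\dots$ of $D$ with $D_t/D_{t-1}=\nabla(\mu_t)$, such that $\mu_s<\mu_t$ implies $s<t$. We use a second induction, on the least $t$ with $g(V^n)\subset D_t$.

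Let $t>0$ and let $\bj$ have weight $\mu_t$. By the first induction, the map $V^n\ra\nabla(\mu_t)$ induced by $g$ equals $\pi_\bj f'$ with $f'\in\cC$. Lift $z_{\mu_t}$ to a weight vector $b\in D_t$. No weight of $D_t$ exceeds $\mu_t$, so $b$ is $U$-invariant. Take $h$ as in ($\dagger$) and put $\theta=(\pi_\bi\otimes1)h$.

The image of $\theta$ lies in $D_t$. Otherwise $\theta$ would induce a non-zero map $V(\bj)\ra\nabla(\mu_s)$ for some $s>t$. This gives $\mu_s\leq\mu_t$, hence $\mu_s=\mu_t$. But that map kills $z_\bj$, which spans the $\mu_t$-weight space, a contradiction. Thus $\theta$ induces $\pi_\bj:V(\bj)\ra D_t/D_{t-1}$, and $g-\theta f'$ has image in $D_{t-1}$. Since $hf'\in\cC$, the claim follows.
\end{proof}

\begin{Lem}\label{split}
Let $f:\nO\ra V^n$ be an $F$-morphism which is non-zero modulo $p$. There is a non-zero tilting $F$-module $S$ such that $f\otimes1_S$ has a left inverse.
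\end{Lem}

\begin{proof}
We first work over $k$. Let $\mathrm{St}_r$ be the Steinberg module of $H$ with highest weight $(p^r-1)\rho$. It is tilting, and it is simple and injective for the $r$th Frobenius kernel. Hence, if a simple module $L(\mu)$ satisfies $\Ext^1_H(L(\mu),\mathrm{St}_r)\neq0$, then $\mu=(p^r-1)\rho+p^r\nu$ with $\Ext^1_H(L(\nu),k)\neq0$, see \cite[II.10.5]{Ja}. Such a $\nu$ is a non-zero dominant element of the root lattice, so
$$\langle\mu-(p^r-1)\rho,2\rho^\vee\rangle\geq p^r.$$
Let $D$ be the cokernel of $f$ over $k$. For large $r$ no weight $\mu$ of $D\otimes\mathrm{St}_r$ satisfies this inequality. Then $\Ext^1_H(D\otimes\mathrm{St}_r,\mathrm{St}_r)=0$, and $f\otimes1_{\mathrm{St}_r}$ has an $H$-linear left inverse over $k$.

This inverse is a map between tilting modules, so it lifts to $\nO$. The composite of the lift with $f\otimes1$ is invertible, as it is the identity modulo $p$. Now take $S=\Ind\mathrm{St}_r$.
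\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
An $H$-morphism $g:V^m\ra V^n$ induces an $F$-morphism
$$\Ind g:\nO[\Pi]\otimes V^m\ra\nO[\Pi]\otimes V^n.$$
This construction is linear and respects composition. The map $\Ind(1\otimes g\otimes1)$ is obtained from $\Ind g$ by tensoring with identities and permuting factors. If $g$ is $F$-linear, then $\Ind g=1\otimes g$.

Let $\Sigma$ consist of the flip of $V^2$, the projection of $V$ onto $\nC[\Pi]$, two maps $\nC\ra\nC[\Pi]\ra\nC$ with composite $1$, and the maps $\Ind g$ for $g\in\Sigma_H$. We regard all of them as maps between tensor powers of $V$. For large $\nO$ they lie in $\cT$. Let $\cL$ be an integral form containing $\Sigma$, and let $g\in\cT$. By Lemma \ref{fg} we have $1_{\nO[\Pi]}\otimes g\in\cL$, and hence $g\in\cL$. So $\cT\subset\cL$. As both consist of lattices, $\cL\subset\cT[1/p]$.

Suppose that $\cL\neq\cT$. By duality there is $f\in\cT(0,n)$, non-zero modulo $p$, with $p^{-1}f\in\cL$. Take $S$ as in Lemma \ref{split}, and realise it as the image of an idempotent $e\in\cT(m,m)$. Composing $p^{-1}f\otimes e$ with the left inverse gives $p^{-1}e\in\cL(m,m)$. The powers of this element do not lie in any lattice, a contradiction.
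\end{proof}

\section{Hecke algebras and cells}

\subsection{Kazhdan-Lusztig cells}
The reference for this subsection is \cite{L1}. Let $\cA=\nZ[v,v^{-1}]$. Write $W=\Omega\ltimes W_a$, where $W_a$ is a Coxeter group and $\Omega$ consists of the elements of length zero. Let $\fW$ be the set of elements $w$ which are minimal in $W_fw$. Put $C_xC_y=\sum_zh_{x,y,z}C_z$.

There are finitely many two-sided cells. For a cell $\bc$, the ideals $\cH_{\leq\bc}$ and $\cH_{<\bc}$ are spanned by the $C_w$ with $w\leq_{LR}\bc$ and $w<_{LR}\bc$ respectively. Let $a$ be the value of Lusztig's $a$-function on $\bc$. For $x,y,z\in\bc$, the Laurent polynomial $h_{x,y,z}$ is invariant under $v\mapsto v^{-1}$ and has degree at most $a$. The coefficients of $v^a$ are the structure constants of a unital ring $J_\bc$ with basis $\{t_w\mid w\in\bc\}$.

We identify $\cH_{\leq\bc}/\cH_{<\bc}$ with $\cA\otimes J_\bc$ by $C_w\mapsto t_w$. The left action of $\cH$ commutes with right multiplication by $J_\bc$, and vice versa. Hence $h\in\cH$ acts on the left as multiplication by an element $\phi(h)$, where $\phi:\cH\ra\cA\otimes J_\bc$ is an algebra homomorphism, and
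\begin{equation}\label{lead}
\phi(C_w)=v^at_w+\text{lower powers of }v\qquad(w\in\bc).
\end{equation}

\begin{Lem}\label{gen}
The ring $J_\bc$ is generated by finitely many of the $t_z$. They can be chosen so that each $t_w$ with $w\in\bc\cap W_a$ is a linear combination of products of at most $\ell(w)$ generators.
\end{Lem}

\begin{proof}
The algebra $\cH$ is generated by the $C_s$ for the simple reflections $s$, together with finitely many $C_\omega$, $\omega\in\Omega$. Take the $t_z$ which occur in the images of these generators under $\phi$, and apply \eqref{lead}.
\end{proof}

\subsection{The $p$-canonical basis}\label{parity}
Let $\mathrm{Fl}$ be the complex affine flag variety of the Langlands dual group of $G$. For $R=\nO$, $\nO[1/p]$ or $\nC$, let $\cP(R)$ be the category of Iwahori-equivariant parity complexes on $\mathrm{Fl}$ with coefficients in $R$ \cite{JMW1}. It is a Krull-Schmidt category, and is monoidal under convolution $*$. Its objects are the summands of sums of shifts of Bott-Samelson complexes.

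Over a field of characteristic zero, the indecomposable objects are the shifts of the intersection complexes $\IC_w$, and we put $\ch\IC_w[n]=v^nC_w$. Over $\nO$ they are the shifts of the parity sheaves $\cE_w$, which remain indecomposable modulo $p$. The $p$-canonical basis is given by
\begin{equation}\label{tri}
\pC_w=\ch(\cE_w\otimes\nC)\in C_w+\sum_{x<w}\nN[v,v^{-1}]\,C_x,
\end{equation}
where $<$ is the Bruhat order. The preorder $\leq^p_L$ is generated by declaring $x\leq_L^pw$ whenever $\pC_x$ occurs in $h\cdot\pC_w$ for some $h\in\cH$. Its equivalence classes are the left $p$-cells. Right and two-sided $p$-cells are defined similarly. The set $\fW$ is a union of right $p$-cells, which are called \emph{antispherical}.

Bott-Samelson complexes are defined over $\nZ$, and their morphism groups commute with flat extension of scalars. Therefore any finite collection of objects and morphisms of $\cP(\nC)$ lifts to $\cP(\nO)$ for large $\nO$.

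\subsection{Truncated convolution}\label{trunc}
Let $\cJ_\bc$ be the category of finite direct sums of the $\IC_w$, $w\in\bc$. For $M\in\cP(\nC)$, let $\Top(M)\in\cJ_\bc$ be the sum of the isotypic components indexed by $\bc$ in the perverse cohomology of $M$ in degree $0$. This is a full functor, and it is already defined over any field of characteristic zero.

Call $n$ a \emph{$\bc$-shift} of $M$ if $\IC_w[n]$ is a summand of $M$ for some $w\in\bc$. For an object over $\nO$ we use the $\bc$-shifts of its complexification. Let $\cP^+$ consist of the objects $M$ with $\ch M\in\cH_{\leq\bc}$ and with no negative $\bc$-shift. It is closed under $M\circ M'=M*M'[a]$.

Lusztig \cite{L2} made $\cJ_\bc$ into a monoidal category with product $X\bullet X'=\Top(X\circ X')$ and Grothendieck ring $J_\bc$. Modulo lower cells, an object $M$ of $\cP^+$ has a canonical truncation map to $\Top(M)$. These maps induce natural isomorphisms
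\begin{equation}\label{mon}
\Top(M\circ M')\cong\Top(M)\bullet\Top(M')\qquad(M,M'\in\cP^+).
\end{equation}
They are compatible with associativity, since the associativity constraint of $\cJ_\bc$ is defined by means of them.

\begin{Th}[{\cite[Theorems 3 and 4]{BO}}]\label{BO}
There is an algebra $\La_\bc=\prod_{y\in Y_\bc}\La_y$ with an action of $F_\bc$, as in Section \ref{tilt}, such that $\cJ_\bc$ is monoidally equivalent to the category of finite-dimensional equivariant $\La_\bc$-bimodules. Let $L_w$ correspond to $\IC_w$. There is an $F_\bc$-fixed point $0\in Y_\bc$ with $\La_0=\nC$, and $w\in\fW$ if and only if $e_0L_w=L_w$.
\end{Th}

\begin{Rem}\label{LV}
Bimodules with $e_0Le_0=L$ are simply representations of $F_\bc$. Thus each $w\in\fW\cap(\fW)^{-1}$ determines a unipotent class and an irreducible representation of its reductive centraliser. By \cite{B} this is the Lusztig-Vogan bijection, which is defined intrinsically by perverse coherent sheaves on the nilpotent cone. In particular it commutes with automorphisms of $G$. We need this only for Theorem \ref{cells}(3).
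\end{Rem}

\section{Main result}

We fix a two-sided cell $\bc$ and use the notation of Section \ref{tilt} with $F=F_\bc$ and $\La=\La_\bc$. We identify $\cJ_\bc$ with the category of equivariant bimodules.

\subsection{Two families of lattices}\label{lattices}
Consider the five objects
$$\La,\qquad\one,\qquad V,\qquad P,\qquad Q$$
of $\cJ_\bc$, which we call \emph{letters}. Here $\one=\La_0$, and $V$ is the representation of Section \ref{rigidity}, on which $\La$ acts through $\La_0$ on both sides. The bimodule $P$ is $\La$ with the regular left action and with the right action through $\La_0=\nC$, and $Q$ is its mirror image. A \emph{word} is a non-empty sequence of letters, and stands also for their tensor product over $\La$. Thus $QP$ is the $F$-module $\La$, and
$$\bx_n:=PV^nQ=\La\otimes V^n\otimes\La\qquad(n\geq1).$$

For large $\nO$ each letter $X$ has two integral versions. The first is a tilting bimodule. Every word is then a tilting bimodule, and the morphisms defined over $\nO$ form lattices
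$$\cT(\bx,\by)\subset\Hom_{\cJ_\bc}(\bx,\by).$$
The second is an object $\tilde X\in\cP(\nO)$ whose complexification is the perverse sheaf $X$. For a word $\bx=X_1\cdots X_m$ put
$$\tilde\bx=\tilde X_1*\dots*\tilde X_m\,[(m-1)a].$$
Then $\tilde\bx\otimes\nC\in\cP^+$, and $\Top(\tilde\bx\otimes\nC)=\bx$ by \eqref{mon}. Let $\cL(\bx,\by)$ be the image of
$$\Top:\Hom_{\cP(\nO)}(\tilde\bx,\tilde\by)\ra\Hom_{\cJ_\bc}(\bx,\by).$$
It is finitely generated over $\nO$. Since $\Top$ is defined and full over $\nO[1/p]$, it spans an $\nO[1/p]$-form of the target. So it is a lattice.

Both families contain the identities and are closed under composition and tensor product; for $\cL$ this follows from \eqref{mon}. Moreover, any given morphism between words lies in both families for large $\nO$. For $\cL$, lift it to $\cP(\nC)$ and apply Section \ref{parity}.

\begin{Prop}\label{equal}
For large $\nO$, we have $\cL(\bx_n,\bx_n)=\cT(\bx_n,\bx_n)$ simultaneously for all $n\geq1$.
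\end{Prop}

\begin{proof}
Take $\nO$ so large that both families contain the following finite set of morphisms:
\begin{enumerate}
\item[(a)] the unit isomorphisms, and their inverses, between a letter $X$ and the words $\La X$, $X\La$ and, when these are non-zero, $\one X$, $X\one$;
\item[(b)] the set $\Sigma$ of Theorem \ref{rigid}, where $V^0$ is read as $\one$;
\item[(c)] two maps $QP\ra V\ra QP$ whose composite is the identity;
\item[(d)] the unit $\one\ra QP$ and the multiplication $PQ\ra\La$ of the algebra $\La$.
\end{enumerate}
By (a), the lattices $\cL(V^m,V^n)$ are an integral form. By (b) and Theorem \ref{rigid}, they equal the $\cT(V^m,V^n)$. By (c), the word $QPV^nQP$ is a retract of $V^{n+2}$ in both families, so $\cL$ and $\cT$ agree on the right-hand side of the adjunction isomorphism
$$\Hom(PV^nQ,\,PV^nQ)\cong\Hom(V^n,\,QPV^nQP).$$
This isomorphism and its inverse are obtained by tensoring with identities and composing with the maps in (a) and (d). So they preserve both families.
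\end{proof}

\subsection{Splitting off the top degree}
The functor $\Top$ sees only one perverse degree. We now show that a summand which it detects has no terms from $\bc$ in any other degree.

\begin{Prop}\label{pure}
For large $\nO$ the following holds for every word $\bx$. If $e\in\End(\tilde\bx)$ is a primitive idempotent with $\Top(e)\neq0$, then $0$ is the only $\bc$-shift of $e\tilde\bx$.
\end{Prop}

\begin{proof}
Let $X,X'$ be letters. The first Chern class of an ample equivariant line bundle on $\mathrm{Fl}$ gives a map $X\ra X[2]$. Let $\eta_X:X\ra X[2a]$ be its $a$th power. The pull-back of this bundle from the first factor of the convolution space is ample relative to the convolution map. By the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, the map
$$\eta_X*1:X*X'[-a]\ra X*X'[a]$$
is an isomorphism on perverse cohomology in degree $0$. Since $\Top$ is full, there is a map $\xi_{X,X'}$ in the opposite direction with
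$$\Top\big((\eta_X*1)\,\xi_{X,X'}\big)=1.$$
Take $\nO$ so large that the finitely many maps $\eta_X$ and $\xi_{X,X'}$ are defined over $\nO$.

Let $\bx=X_1\cdots X_m$. For $i<m$, let $\eta_i$ act as $\eta_{X_i}$ on the $i$th factor of $\tilde\bx$, and let $\xi_i$ act as $\xi_{X_i,X_{i+1}}$ on the factors $i$ and $i+1$. These maps have degrees $2a$ and $-2a$, and $\Top(\eta_i\xi_i)=1$ by \eqref{mon}. If $i<j$, then $\eta_i$ and $\xi_j$ act on different factors and commute. Therefore
$$\varepsilon=(\eta_{m-1}\xi_{m-1})\cdots(\eta_1\xi_1)=(\eta_{m-1}\cdots\eta_1)(\xi_{m-1}\cdots\xi_1)$$
satisfies $\Top(\varepsilon)=1$ and factors through $\tilde\bx[-2(m-1)a]$.

The ring $e\End(\tilde\bx)e$ is local, and $e\varepsilon e$ maps to the identity in a non-zero quotient of it. So $e\varepsilon e$ is a unit, and $e\tilde\bx$ is a summand of $\tilde\bx[-2(m-1)a]$ as well as of $\tilde\bx$. The $\bc$-shifts of $\tilde\bx$ lie in $[0,2(m-1)a]$, and those of $\tilde\bx[-2(m-1)a]$ lie in $[-2(m-1)a,0]$. The result follows.
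\end{proof}

\subsection{Proof of Theorem \ref{basis}}
Take $\nO$ so large that Propositions \ref{equal} and \ref{pure} hold for every cell, and that the bimodules $L_z$ for the generators $t_z$ of Lemma \ref{gen} are complexifications of tilting bimodules. By Lemma \ref{embed} this is possible for almost all $p$. We argue by induction on $\bc$, so we assume that $\pC_w\in\cH_{<\bc}$ whenever $w<_{LR}\bc$. For a tilting bimodule $T$, let $[T]\in J_\bc$ be the class of $T\otimes\nC$.

Let $T$ be indecomposable. It is a summand of $\La\otimes T\otimes\La$, hence of $\bx_n$ for all large $n$. By Proposition \ref{equal}, the functor $\Top$ maps $\End(\tilde\bx_n)$ onto the endomorphism ring of the tilting bimodule $\bx_n$. Write $1\in\End(\tilde\bx_n)$ as a sum of primitive orthogonal idempotents. Their non-zero images are primitive, because non-zero quotients of local rings are local. So $T$ is isomorphic to the image of $\Top(e)$ for one of these idempotents $e$.

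We have $e\tilde\bx_n\cong\cE_w[j]$ for some $w$ and $j$. As this is a summand of $\tilde\bx_n$, we have $\pC_w\in\cH_{\leq\bc}$, and so $w\leq_{LR}\bc$. Since $\Top(e)\neq0$, the induction hypothesis forces $w\in\bc$. By Proposition \ref{pure}, $j=0$ and
\begin{equation}\label{class}
\pC_w\equiv\sum_{x\in\bc}[T\otimes\nC:L_x]\,C_x\mod\cH_{<\bc}.
\end{equation}
By \eqref{tri}, $w$ is the largest index occurring in $[T]$. It therefore depends only on $T$, and we denote it by $w(T)$.

Suppose that $w(T)=w(T')$, and use the same $n$ for both. Then $e\tilde\bx_n\cong e'\tilde\bx_n$. Applying $\Top$ and Proposition \ref{equal}, we get $T\cong T'$.

It remains to show that every $w\in\bc$ occurs. The classes of tilting bimodules span a subring of $J_\bc$ which contains a set of generators, so they span $J_\bc$. Write $t_w=\sum_Tn_T[T]$, where $T$ runs over indecomposables. Among those with $n_T\neq0$, choose one with $w(T)$ maximal in the Bruhat order. The coefficient of $t_{w(T)}$ in the sum is then $n_T$, so $w(T)=w$.

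Now \eqref{class} gives (2), and shows that $\pC_w\in\cH_{\leq\bc}$ for all $w\leq_{LR}\bc$. Together with \eqref{tri} this gives (1). \qed

\medskip

We record a bound on the weights of $T_w$. If $w\in\bc\cap W_a$, then by \eqref{tri} and Lemma \ref{gen} each constituent of $T_w\otimes\nC$ is a summand of a tensor product over $\La$ of at most $\ell(w)$ bimodules from a fixed finite set. So there is a constant $\kappa$, independent of $p$, such that
\begin{equation}\label{weights}
|\langle\lambda+\rho,\alpha^\vee\rangle|\leq\kappa\,(\ell(w)+1)
\end{equation}
for all weights $\lambda$ of $T_w$ and all roots $\alpha$ of $H$.

\begin{Cor}\label{small}
Let $p$ be as in Theorem \ref{basis} and let $w\in\bc$. If $F_\bc^\circ$ is a torus, or if $\kappa(\ell(w)+1)<p$, then $\pC_w\equiv C_w\bmod\cH_{<\bc}$.
\end{Cor}

\begin{proof}
Multiplying by an element of $\Omega$, we may assume that $w\in W_a$. All dominant weights of $T_w$ lie in the lowest alcove, so $T_w\otimes k$ is a semisimple $H$-module. Averaging over $\Pi$ and using the splitting of $\La\otimes\La\ra\La$, we can project $H$-morphisms onto morphisms of equivariant bimodules. Hence $T_w\otimes k$ is semisimple as an equivariant bimodule, with endomorphism ring $\End(T_w)\otimes k$. This ring is local, so it equals $k$. Thus $T_w\otimes\nC$ is simple.
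\end{proof}

\subsection{Cells of tilting bimodules}
Write $T(\mu)\leq T(\lambda)$ if $T(\mu)$ is a summand of $S\otimes T(\lambda)$ for some tilting $H$-module $S$. This is a preorder, and $\fC(H)$ is the associated poset. It is the same over $\nO$ and over $k$.

For a tilting $H$-module $D$, let $\langle D\rangle\subset\fC(H)$ be the lower set generated by the cells of its indecomposable summands. For a tilting bimodule $T$ put
$$\sigma(T)=\{(y,\bd)\mid y\in Y,\ \bd\in\langle Te_y\rangle\}.$$
This is a $\Pi$-stable lower set in $Y\times\fC(H)$.

\begin{Lem}\label{bim}
Let $\nO$ be large and let $T,T'$ be tilting bimodules.
\begin{enumerate}
\item $T'$ is a summand of $S\otimes_\La T$ for some tilting bimodule $S$ if and only if $\sigma(T')\subset\sigma(T)$.
\item $T'$ is a summand of $S\otimes_\La T\otimes_\La S'$ for some tilting bimodules $S,S'$ if and only if $\langle T'\rangle\subset\langle T\rangle$.
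\item The sets $\sigma(T)$ with $T$ indecomposable are exactly the lower sets generated by a single $\Pi$-orbit.
\end{enumerate}
\end{Lem}

\begin{proof}
The conditions in (1) and (2) are necessary, because a tensor product over $\La$ is a summand of the tensor product over $\nO$.

Suppose that $\sigma(T')\subset\sigma(T)$. As an $H$-equivariant right $\La$-module, $T'e_y$ is a summand of $T'e_y\otimes\La_y$. It is therefore a summand of $V^n\otimes Te_y\otimes\La_y$ for some $n$, where $\La$ acts on the last factor. Let $g=\sum E_{ij}\otimes E_{ji}\in\La_y\otimes\La_y$, where the $E_{ij}$ are matrix units. This element is $H$-invariant and defined over $\nO$ for large $\nO$. It satisfies $g^2=1$ and $(b\otimes1)g=g(1\otimes b)$. Right multiplication by $g$ thus exchanges the two right actions of $\La$ on $Te_y\otimes\La_y$.

Summing over $y$, we find a tilting $F$-module $M$ such that $T'$ is a summand of $M\otimes T$ as an $H$-equivariant right $\La$-module. After applying $\Ind$ and replacing $M$ by $\nO[\Pi]\otimes M$, this holds $F$-equivariantly. As a bimodule, $T'$ is a summand of $\La\otimes T'$, and hence of
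$$\La\otimes M\otimes T=(\La\otimes M\otimes\La)\otimes_\La T.$$
This proves (1).

If $\langle T'\rangle\subset\langle T\rangle$, then applying $\Ind$ in the same way shows that the $F$-module $T'$ is a summand of $M\otimes T$ for some tilting $F$-module $M$. So the bimodule $T'$ is a summand of $\La\otimes M\otimes T\otimes\La$. This proves (2).

Given $(y,\bd)$, choose $D\in\bd$ and put $Z=\La\otimes\Ind(D\otimes\La_y)$. Here $\La$ acts on the left on the first factor and on the right on the second. The $H$-modules $\La$ and $\La_y$ have trivial summands, so $\sigma(Z)$ is the lower set generated by the orbit of $(y,\bd)$. Some indecomposable summand $T$ of $Z$ has $(y,\bd)\in\sigma(T)$, and then $\sigma(T)=\sigma(Z)$.

Conversely, let $T$ be indecomposable. Then $\sigma(T)$ is a finite union of such sets $\sigma(Z_i)$. By (1), $T$ is a summand of $\bigoplus_iS\otimes_\La Z_i$ for some $S$. It is then a summand of one of the terms, and $\sigma(T)=\sigma(Z_i)$ for that $i$.
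\end{proof}

\subsection{Proof of Theorem \ref{cells}}
\emph{Parts (1) and (2).} By Theorem \ref{basis}(1), $x\leq^p_{LR}w$ implies $x\leq_{LR}w$. So $\bc$ is a union of two-sided $p$-cells, and the preorders on $\bc$ can be computed in $\cH_{\leq\bc}/\cH_{<\bc}$. There $h\cdot\pC_w=\phi(h)[T_w]$. The element $\phi(h)$ is an $\cA$-linear combination of the $[T_z]$, and by \eqref{lead} the coefficient of $v^a$ in $\phi(\pC_z)$ is $[T_z]$. Hence, for $x,w\in\bc$,
$$x\leq_L^pw\iff T_x\text{ is a summand of }S\otimes_\La T_w\text{ for some tilting bimodule }S.$$
The same argument applies on the right, and therefore on both sides.

When a finite group acts on a poset, the elements of an orbit are pairwise incomparable. So an orbit can be recovered from the lower set that it generates, and (1) follows from Lemma \ref{bim}. The left $p$-cells in the two-sided $p$-cell labelled by $\bd$ correspond to the orbits in $Y\times\Pi\bd$. These are finite in number and pairwise incomparable. By Theorem \ref{BO}, a right $p$-cell is antispherical if and only if its label lies in $\{0\}\times\fC(H)$. Since $\{0\}\times\Pi\bd$ is a single orbit, (2) follows.

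\emph{Part (3).} Let $\cN(G)$ be the set of conjugacy classes of sequences in the statement. Unipotent classes correspond to conjugacy classes of homomorphisms $\varphi:SL_2\ra G$, and the reductive centraliser is $F_\varphi=Z_G(\varphi)$. Separating the first term of a sequence gives
\begin{equation}\label{recN}
\cN(G)=\bigsqcup_\varphi\,\cN(F_\varphi^\circ)/F_\varphi.
\end{equation}
By (1), it suffices to construct bijections $\fC(H)\cong\cN(H)$, compatible with isomorphisms, for all connected reductive groups $H$ of rank at most that of $G$. Only finitely many root systems occur, so we may take $p$ large for all of them.

We use the following result of \cite[\S 7]{AHR1}, see also \cite[Theorem 4.1]{AHR2}. Suppose that the derived group is simply connected and that $p$ exceeds the Coxeter number. Let $w,w'\in\fW$, and let $\lambda,\lambda'$ be dominant weights in the lower closures of the alcoves containing $w\cdot_p0$ and $w'\cdot_p0$. Then $T(\lambda)$ and $T(\lambda')$ lie in the same cell if and only if $w$ and $w'$ lie in the same right $p$-cell.

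In particular every cell contains a module with trivial central character. Comparing central characters in tensor products, we see that $\fC(H)$ depends only on the adjoint group of $H$. The same is true of $\cN(H)$. So we may work with an adjoint group, which we again call $G$. Parts (1) and (2) give
\begin{equation}\label{recC}
\fC(G)\cong\bigsqcup_\varphi\,\fC(F_\varphi^\circ)/F_\varphi.
\end{equation}

This bijection commutes with automorphisms of $G$. Indeed, each label on the right is attained by some $T_w$ with $e_0T_we_0=T_w$, namely a summand of $\Ind D$ for a suitable $D$. The label is determined by the character of $T_w$. This character is determined by $\pC_w$ and the Lusztig-Vogan bijection, and both are compatible with automorphisms (Remark \ref{LV}).

Next we show that, starting from any cell and iterating \eqref{recC}, we reach a torus after finitely many steps. A step with $\varphi$ non-trivial lowers the dimension of the group. In a step with $\varphi$ trivial and $G\neq1$, the cell of an element $w\in\fW$, $w\neq1$, is sent to the cell of a summand $T(\lambda)$ of $T_w$. This is the cell of an element $w'\in\fW$ with
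$$\ell(w')=\sum_{\alpha>0}\left\lfloor\frac{\langle\lambda+\rho,\alpha^\vee\rangle}{p}\right\rfloor.$$
By \eqref{weights}, $\ell(w')<\ell(w)$ once $p$ exceeds a constant independent of $w$. So only finitely many consecutive steps have $\varphi$ trivial.

Iterating \eqref{recN} also ends at a torus, by the definition of $\cN(G)$. For a torus both sets have one element. By induction on $n$, the recursions \eqref{recN} and \eqref{recC} now give bijections, compatible with isomorphisms, between the elements of $\fC(H)$ and of $\cN(H)$ which first reach a torus after $n$ steps. This proves (3). \qed

\section{Examples}

\begin{Exa}\label{affcell}
Suppose that $F_\bc$ is connected with simply connected derived group. This holds for every cell when $G=GL_n$, and for the lowest cell when $G$ is simply connected. Then $F_\bc$ fixes $Y_\bc$ pointwise and its projective representations lift, so we may take $\La_\bc=\nC^m$. The elements of $\bc$ are labelled $w(i,\lambda,j)$, where $1\leq i,j\leq m$ and $\lambda$ is a dominant weight of $F_\bc$. The layer takes the shape of an affine cell ideal in the sense of \cite{KX}:
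$$\cH_{\leq\bc}/\cH_{<\bc}\cong\cA^m\otimes_\cA B\otimes_\cA\cA^m,\qquad C_{w(i,\lambda,j)}\mapsto v_i\otimes[\Delta(\lambda)]\otimes v_j,$$
where $B$ is the representation ring of $F_\bc$ over $\cA$. Theorem \ref{basis} says that, for large $p$,
$$\pC_{w(i,\lambda,j)}\mapsto v_i\otimes[T(\lambda)]\otimes v_j.$$
To see that the labels match, send $w$ to the index of the highest weight constituent of $T_w$. This map is injective and sends each element to one below or equal to it in the Bruhat order, so it is the identity. Thus passing from the Kazhdan-Lusztig basis to the $p$-canonical basis changes only the basis of the commutative ring $B$.
\end{Exa}

\begin{Exa}
In rank two, the cells other than the lowest one have the following groups $F_\bc$.
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{|c|cc|ccc|cccc|}\hline
G&\multicolumn{2}{c|}{SL_3}&\multicolumn{3}{c|}{Sp_4}&\multicolumn{4}{c|}{G_2}\\\hline
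\text{class}&(3)&(2,1)&(4)&(2^2)&(2,1^2)&G_2&G_2(a_1)&\tilde A_1&A_1\\
F_\bc&\mu_3&\mathbb G_m&\mu_2&O_2&\mu_2\times SL_2&1&S_3&SL_2&SL_2\\\hline
\end{array}$$
Let $p$ be large. If $F_\bc^\circ$ is a torus, then $\bc$ is a single two-sided $p$-cell. If $F_\bc^\circ=SL_2$, it splits into a chain of two-sided $p$-cells indexed by $\nN$. The two-sided $p$-cells in the lowest cell repeat the list for the whole group.

For the two cells of type $\tilde G_2$ with $F_\bc=SL_2$, write $n+1=a_rp^r+\dots+a_0$ in base $p$, with $a_r\neq0$. The tilting characters of $SL_2$ give
$$\pC_{w(i,n,j)}\equiv\sum_{n'}C_{w(i,n',j)}\mod\cH_{<\bc},$$
where $n'+1$ runs over the distinct numbers $a_rp^r\pm a_{r-1}p^{r-1}\pm\dots\pm a_0$. The two-sided $p$-cell of $w(i,n,j)$ is determined by $r$, and its left $p$-cell by the pair $(r,j)$.
\end{Exa}

\begin{Rem}\label{large}
For the lowest cell of a simply connected group, Example \ref{affcell} gives $\pC_w=C_w$ whenever $\lambda=0$. By \cite{RW}, these equalities imply Lusztig's character formula when $p$ is at least twice the Coxeter number. Williamson \cite{W} showed that this formula fails for $SL_n$ at primes which grow exponentially with $n$. So the bound in Theorem \ref{basis} cannot be polynomial in the rank. This argument does not exclude a smaller bound in Theorem \ref{cells}.

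Andersen \cite{A1} conjectured that tilting characters agree with their quantum analogues in the lowest $p^2$-alcove. Corollary \ref{small} gives such an agreement in a range of lengths linear in $p$, but only modulo lower cells, so it does not settle that conjecture.
\end{Rem}

\end{document}
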